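\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\re}{\operatorname{Re}}
\newcommand{\inj}{\operatorname{inj}}
\newcommand{\arsinh}{\operatorname{arsinh}}
\newcommand{\arcosh}{\operatorname{arcosh}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\theoremstyle{definition}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}[lemma]{Corollary}

\begin{document}
\sloppy

{\Large
\begin{center}
Finite parts of the spectrum of a hyperbolic surface:\\
uniform stability and a counterexample to\\ the Buser--Courtois conjecture
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}}

\bigskip
\centerline{{\bf Abstract}}
\bigskip

Buser and Courtois proved that two closed hyperbolic surfaces of genus $g$ with
injectivity radius at least $\varepsilon$ are isospectral as soon as their first
$m(g,\varepsilon)$ eigenvalues coincide. They conjectured that $m$ can be chosen
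independent of $\varepsilon$. We disprove this in every genus $g\ge2$ by showing that
$$
m(g,\varepsilon)\ge (g-1)\Bigl(\frac15\log\frac1\varepsilon-3\Bigr)
$$
for small $\varepsilon$. We also show that $\varepsilon$ does disappear from the
corresponding stability problem if the data are all the eigenvalues in
$[0,\frac14+R^2]$. For large $R$ these data determine the genus, and they determine
the lengths of closed geodesics up to any fixed length with error $CR^{-\alpha}$,
where $C$ and $\alpha>0$ do not depend on the injectivity radius. The proof compares
two Selberg zeta functions whose spectral zeros coincide in a disk. Together the two
results show that the number of eigenvalues needed to determine the genus has exact
order $\log(1/\varepsilon)$.

\bigskip
\medskip

{\bf 1. Introduction.}

The eigenvalues of the Laplacian on a closed hyperbolic surface are the squared
frequencies of its free vibrations. By Huber's theorem \cite{Huber}, they carry the
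same information as the lengths of the closed geodesics. A detailed account of the
subject is given in the book \cite{Buser}, and of the Selberg zeta function in
\cite{Hejhal}.

The full spectrum determines a generic surface \cite{Wolpert}, but not every surface
\cite{Vigneras}. For finite data the basic result is due to Buser and Courtois
\cite{BC} (see also \cite[\S14.10]{Buser}): there is an integer $m(g,\varepsilon)$
such that two surfaces of genus $g$ with injectivity radius at least $\varepsilon$,
whose eigenvalues with indices $j\le m(g,\varepsilon)$ coincide, are isospectral.
They conjectured that a bound depending only on $g$ exists. Quantitative results for
the length spectrum were obtained in \cite{Parlier}. To our knowledge the conjecture
has remained open. In this paper we disprove it (Theorem~\ref{th_counter}) and prove a
stability estimate that is uniform in the injectivity radius
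(Theorem~\ref{th_stab}).

Our starting point is the treatment of the inverse resonance problem by Geynts and
Shkalikov \cite{GS19,GS16}, which continues \cite{MSW}. If the zeros of two entire
functions coincide in a disk of radius $R$, the tail of the Hadamard product of their
ratio is small in a smaller disk, and the remaining exponential factor is fixed by a
normalization on a ray. A priori bounds then take care of the high frequencies in the
inversion integral. We carry this scheme over to the Selberg zeta function. In it the
accuracy is governed by the radius of the disk, and not by the number of zeros. On a
thin surface arbitrarily many eigenvalues fit into a small disk, and this is where we
find the counterexample. Its construction is geometric and does not use the estimate
of the ratio, which supplies the bound in the opposite direction.

Three further ideas are borrowed. Eigenvalues in collars are counted by separation of
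variables as in \cite{JZ}. The spectrum of a cover is split according to characters,
as in \cite{Randol}. Lemma~\ref{lem_odd} adapts Roelcke's argument with overlapping
cusp regions for the modular group (see \cite[Ch.~11]{Iwaniec}).

In what follows a surface is closed, connected, orientable and of curvature $-1$. Its
genus is $g_X$, its injectivity radius is $\inj X$, and its eigenvalues are
$0=\lambda_0(X)<\lambda_1(X)\le\dots$. The lengths of its primitive unoriented closed
geodesics are $\ell_1(X)\le\ell_2(X)\le\dots$. We put
$$
N_X(r)=\#\Bigl\{j:\lambda_j\le\tfrac14+r^2\Bigr\},\qquad
F_X(t)=\sum_j\ell_j\Bigl\lfloor\frac t{\ell_j}\Bigr\rfloor ,
$$
and for $\re s>1$
$$
Z_X(s)=\prod_j\prod_{k\ge0}\bigl(1-e^{-(s+k)\ell_j}\bigr)^2,
$$
$$
P_X(s)=\frac12\Bigl(\frac{Z_X'}{Z_X}(s)-\frac{Z_X'}{Z_X}(s+1)\Bigr)
=\sum_j\frac{\ell_j}{e^{s\ell_j}-1}.
$$
Thus $Z_X$ is the Selberg zeta function, and $F_X(t)$ counts all closed geodesics of
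length at most $t$, each weighted by its primitive length. We write
$\psi=\Gamma'/\Gamma$. The letter $C$ denotes absolute constants; any other dependence
is shown by subscripts.

The problem is to find out what a finite part of the spectrum says about a surface
when nothing is known about its injectivity radius.

\bigskip

{\bf 2. Preliminary estimates.}
We use the following classical facts.

\begin{theorem}[\cite{Buser}, Theorems 4.1.1, 4.1.6, Lemma 6.6.4; \cite{Hejhal}]
\label{th_known}
Let $X$ have genus $g$.

{\rm (a)} The primitive closed geodesics of length $\ell\le2\arsinh1$ are simple, and
there are at most $3g-3$ of them. They have disjoint collars
$|x|\le\arsinh(1/\sinh\frac\ell2)$ with metric
$dx^2+\ell^2\cosh^2x\,d\theta^2$, $\theta\in\mathbb R/\mathbb Z$, whose boundary
circles have length at least $2$. The injectivity radius at a point of a collar equals
$\arsinh(\sinh\frac\ell2\cosh x)$. Outside the collars it exceeds $\arsinh1$.

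{\rm (b)} $\#\{j:\ell_j\le L\}\le Cge^L$ for all $L>0$.

{\rm (c)} There is a constant $c_X$ such that for $\re s>1$
\begin{equation}\label{eq_trace}
\frac{Z_X'}{Z_X}(s)=(2s-1)\Bigl[(2g-2)\psi(s)+c_X+
\sum_{j\ge0}\Bigl(\frac1{\lambda_j+s(s-1)}-\frac1{\lambda_j+1}\Bigr)\Bigr].
\end{equation}
\end{theorem}

Formula \eqref{eq_trace} is the trace formula for the resolvent, or equivalently the
logarithmic derivative of the Hadamard factorization of $Z_X$. The zeros
$s=\frac12\pm i\sqrt{\lambda_j-1/4}$ of $Z_X$ are called spectral.

\begin{lemma}\label{lem_ray}
If $\re s\ge2$, then $|P_X(s)|\le Cg_X/\re s$.
\end{lemma}

{\bf Proof.} Let $\sigma=\re s$. Since $x/(e^x-1)\le Ce^{-3x/4}$ for $x>0$,
$$
|P_X(s)|\le\sum_j\frac{\ell_j}{e^{\sigma\ell_j}-1}
\le\frac C\sigma\sum_je^{-3\ell_j/2}.
$$
The last sum is at most $Cg_X$ by Theorem~\ref{th_known}(b). \qed

\medskip
Call a primitive closed geodesic $\gamma$ short if its length $\ell$ is at most $1$.
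For such $\gamma$ put $w_\gamma=\arcosh(1/\ell)$, and let
$$
B_X=\frac2\pi\sum_{\gamma\ \rm short}w_\gamma .
$$
In the next lemma it is essential that the remainder does not involve $B_X$.

\begin{lemma}\label{lem_count}
For all $r>0$
\begin{equation}\label{eq_lower}
N_X(r)\ge\sum_{\gamma\ \rm short}
\Bigl(\frac{2w_\gamma r}\pi-\frac1{2\pi r}-1\Bigr),
\end{equation}
and for $r\ge1$
\begin{equation}\label{eq_weyl}
|N_X(r)-B_Xr|\le Cg_Xr^2 .
\end{equation}
\end{lemma}

{\bf Proof.} For a short geodesic $\gamma$ write $w=w_\gamma$, and let $K_\gamma$ be
the part $|x|\le w$ of its collar. On $K_\gamma$ we have $\ell\cosh x\le1$. The
substitution $u=e^{2\pi ik\theta}v(x)/\sqrt{\cosh x}$ turns the equation
$-\Delta u=(\frac14+r^2)u$ into
\begin{equation}\label{eq_ode}
-v''+V_kv=r^2v,\qquad
V_k=\frac1{4\cosh^2x}+\Bigl(\frac{2\pi k}{\ell\cosh x}\Bigr)^2 .
\end{equation}
Let $D_k$ be the number of Dirichlet eigenvalues of $K_\gamma$ in the $k$-th mode
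that do not exceed $\frac14+r^2$. By Sturm's theorem, $D_k$ is the number of zeros in
$(-w,w]$ of the nontrivial solution of \eqref{eq_ode} with $v(-w)=0$.

For $k=0$ write $v=A\sin\varphi$, $v'=rA\cos\varphi$. Then
$\varphi'=r-r^{-1}V_0\sin^2\varphi$ and $\int V_0\,dx\le\frac12$. Hence
$$
\frac{2wr}\pi-\frac1{2\pi r}-1\le D_0\le\frac{2wr}\pi .
$$
The cylinders $K_\gamma$ are disjoint, so the minimax principle gives
\eqref{eq_lower}, and with it the lower bound in \eqref{eq_weyl}.

Now let $r\ge1$. We bound $N_X(r)$ from above by the sum of the Neumann counting
functions of the cylinders $K_\gamma$ and of their complement $M$.

On $K_\gamma$ the Rayleigh quotient in the $k$-th mode is at least $(2\pi k)^2$, so
only the modes $|k|\le r$ contribute. Each contributes at most $D_k+2$. Let
$1\le|k|\le r$. Since $\ell\cosh x\le2e^{|x|-w}$, we have $V_k\ge r^2$ outside two
end intervals of length at most $\log(r/|k|)$. Between these intervals $v$ has at
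most one zero. Inside them its zeros are at least $\pi/r$ apart. Thus
$$
D_k\le3+\frac{2r}\pi\log\frac r{|k|}.
$$
As $\sum_{1\le k\le r}\log(r/k)\le r$, the contribution of $K_\gamma$ is at most
$2wr/\pi+Cr^2$.

The set $M$ is the union of the annuli $1\le\ell\cosh x\le2$ in the collars of the
short geodesics and of a remaining set $M_1$. The annuli are bi-Lipschitz equivalent
to a fixed flat cylinder, with an absolute constant. By Theorem~\ref{th_known}(a),
balls of radius $\delta\le2/5$ centred in $M_1$ are embedded and lie in $M$. Cover
$M_1$ by such balls centred at a maximal $\delta$-separated subset, and cut the
annuli into rectangles with sides comparable to $\delta$. The area of $X$ is
$4\pi(g_X-1)$, so we obtain at most $Cg_X\delta^{-2}$ sets, and they have bounded
overlap. If $u$ has zero mean on each of them, the Poincar\'e inequality gives
$$
\int_M|u|^2\le C\delta^2\int_M|\nabla u|^2 .
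$$
Take $\delta=c/r$ with a small absolute constant $c$. Then the Rayleigh quotient of
$u$ exceeds $\frac14+r^2$, so $M$ contributes at most $Cg_Xr^2$. \qed

\bigskip

{\bf 3. Statement of the problem. A priori conditions on the surfaces.}

In Sections 4--6 we consider two surfaces $X$ and $Y$. The only a priori condition is
$g_X,g_Y\le g$. We suppose that for some $R\ge512$
\begin{equation}\label{eq_same}
\text{the eigenvalues of $X$ and $Y$ in $[0,\tfrac14+R^2]$ coincide, with
multiplicities.}
\end{equation}
In other words, the spectral zeros of $Z_X$ and $Z_Y$ in the disk
$|s-\frac12|\le R$ coincide. We want to compare $g_X$ with $g_Y$ and to estimate
$|\ell_j(X)-\ell_j(Y)|$, with constants independent of $\inj X$ and $\inj Y$.

In Section 7 condition \eqref{eq_same} is replaced by the equality of a prescribed
number of eigenvalues. There $m(g,\varepsilon)$ is the least $m$ with the following
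property: if $g_X=g_Y=g$, both injectivity radii are at least $\varepsilon$, and
$\lambda_j(X)=\lambda_j(Y)$ for $j\le m$, then $X$ and $Y$ are isospectral. The
Buser--Courtois conjecture asserts that
$\sup_{\varepsilon>0}m(g,\varepsilon)<\infty$.

\bigskip

{\bf 4. The method of obtaining the estimates.}
First we reduce the comparison of lengths to the comparison of $F_X$ and $F_Y$.

\begin{lemma}\label{lem_match}
Let $L\ge1$, $T=L+1$ and $\eta=\int_0^T|F_X-F_Y|\,dt$. If $\eta$ is small enough in
terms of $g$ and $L$, then
$$
|\ell_j(X)-\ell_j(Y)|\le C_{g,L}\,\eta^{2\cdot4^{-j}}
$$
for every $j$ with $\min(\ell_j(X),\ell_j(Y))\le L$.
\end{lemma}

{\bf Proof.} Put $f_\ell(t)=\ell\lfloor t/\ell\rfloor$. Then $f_\ell(t)=0$ for
$0\le t<\ell$, and $f_\ell(t)\ge t/2$ for $t\ge\ell$. We claim that
\begin{equation}\label{eq_saw}
\int_0^T|f_\ell-f_{\ell'}|\,dt\le2T^2\sqrt\delta
\qquad\text{if }0<\ell\le\ell'\le\ell+\delta,\ \delta\le1 .
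\end{equation}
If $\ell\le\sqrt\delta$, both functions lie between $t-\ell'$ and $t$, and
$\ell'\le2\sqrt\delta$, which gives \eqref{eq_saw}. If $\ell>\sqrt\delta$, write
$f_\ell=\ell\sum_{k\ge1}\mathbf 1_{[k\ell,\infty)}$ and compare term by term. The
integral is at most
$\sum_{k\le T/\ell}(\ell k\delta+T\delta)\le2T^2\delta/\ell$, which again gives
\eqref{eq_saw}.

The indices in the statement are $1,\dots,J$, where $J\le Cge^L$. Put $\delta_0=0$
and $\delta_j=\max_{i\le j}|\ell_i(X)-\ell_i(Y)|$. Suppose that $j\le J$ and
$\delta_{j-1}\le1$. By symmetry assume $\ell_j(X)\le\ell_j(Y)$, and let
$t_j=\min(\ell_j(Y),T)$. On the interval $(\ell_j(X),t_j)$ the terms of $F_Y$ with
indices $i\ge j$ vanish, while those of $F_X$ sum to at least $t/2$. Applying
\eqref{eq_saw} to the terms with $i<j$, we get
$$
\frac{(t_j-\ell_j(X))^2}4\le\int_{\ell_j(X)}^{t_j}\frac t2\,dt
\le\eta+2JT^2\sqrt{\delta_{j-1}} .
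$$
If the right side is less than $\frac14$, then $t_j<T$,so $t_j=\ell_j(Y)$ and
$\delta_j\le C_{g,L}(\eta^{1/2}+\delta_{j-1}^{1/4})$. The lemma follows by induction
on $j$. \qed

\begin{lemma}\label{lem_planch}
We have
\begin{equation}\label{eq_integral}
\int_0^\infty|F_X(t)-F_Y(t)|^2e^{-4t}dt
=\frac1{2\pi}\int_{-\infty}^\infty
\frac{|P_X(2+iy)-P_Y(2+iy)|^2}{4+y^2}\,dy .
\end{equation}
\end{lemma}

{\bf Proof.} The Laplace transform of $f_\ell$ is $\ell/(s(e^{s\ell}-1))$, so that of
$F_X$ is $P_X(s)/s$. By Theorem~\ref{th_known}(b), $F_X(t)\le Cgte^t$. It remains to
apply Plancherel's theorem on the line $\re s=2$. \qed

\medskip
It is therefore enough to estimate the integral on the right of \eqref{eq_integral}.

\bigskip

{\bf 5. Estimate of the integral \eqref{eq_integral}.}
We split the integral at $|y|=R/10$. The outer part is estimated a priori, and the
inner part by means of \eqref{eq_same}.

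\bigskip

{\bf 5.1. The integral over $|y|>R/10$.}
By Lemma~\ref{lem_ray},
\begin{equation}\label{eq_outer}
\int_{|y|>R/10}\frac{|P_X(2+iy)-P_Y(2+iy)|^2}{4+y^2}\,dy\le\frac{Cg^2}R .
\end{equation}

\bigskip

{\bf 5.2. The integral over $|y|\le R/10$.}
The counting functions $N_X$ and $N_Y$ admit no bound in terms of $g$ alone. Under
condition \eqref{eq_same} their difference does.

\begin{lemma}\label{lem_diff}
The function $n(r)=N_X(r)-N_Y(r)$ vanishes for $0\le r\le R$, and
$|n(r)|\le Cgr^2$ for $r\ge1$.
\end{lemma}

{\bf Proof.} The first assertion is \eqref{eq_same}. Since $n(1)=0$, estimate
\eqref{eq_weyl} with $r=1$ gives $|B_X-B_Y|\le Cg$. Applying \eqref{eq_weyl} again,
for arbitrary $r\ge1$, gives the second assertion. \qed

\medskip
The next lemma is the analogue of the estimate of the ratio in \cite{GS16}.

\begin{lemma}\label{lem_ratio}
There is $R_0=R_0(g)$ such that for $R\ge R_0$ we have $g_X=g_Y$ and
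\begin{equation}\label{eq_ratio}
|P_X(s)-P_Y(s)|\le Cg\Bigl(R^{-2/3}+\frac{|s|^2}{R^2}\Bigr),
\qquad\re s\ge2,\ |s|\le R/8 .
\end{equation}
\end{lemma}

{\bf Proof.} Put $z=s-\frac12$, so that
$\lambda+s(s-1)=r^2+z^2$ when $\lambda=\frac14+r^2$. Subtract the formulas
\eqref{eq_trace} for $X$ and $Y$. The common eigenvalues cancel. In the remaining
terms replace $1/(\lambda+1)$ by $1/r^2$, which changes only the constant. We obtain
\begin{equation}\label{eq_logder}
\frac{Z_X'}{Z_X}(s)-\frac{Z_Y'}{Z_Y}(s)
=(2s-1)\bigl[2(g_X-g_Y)\psi(s)+c\bigr]+H(z),
\end{equation}
where $c$ does not depend on $s$ and
$$
H(z)=2z\int_R^\infty\Bigl(\frac1{r^2+z^2}-\frac1{r^2}\Bigr)dn(r).
$$
The function $H$ is holomorphic for $|z|<R$. For $|z|\le R/2$ and $r\ge R$,
$$
\Bigl|\frac\partial{\partial r}\Bigl(\frac1{r^2+z^2}-\frac1{r^2}\Bigr)\Bigr|
=\Bigl|\frac{2z^2(2r^2+z^2)}{r^3(r^2+z^2)^2}\Bigr|\le\frac{8|z|^2}{r^5}.
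$$
Integration by parts and Lemma~\ref{lem_diff} give $|H(z)|\le Cg|z|^3/R^2$ for
$|z|\le R/2$. By Cauchy's estimate for $H'$,
$$
\bigl|H(s-\tfrac12)-H(s+\tfrac12)\bigr|\le Cg|s|^2/R^2,\qquad2\le|s|\le R/8 .
$$
Now take the difference of \eqref{eq_logder} at $s$ and $s+1$, and use
$\psi(s+1)=\psi(s)+1/s$. With another constant $c'$, we get
\begin{equation}\label{eq_rep}
\Bigl|P_X(s)-P_Y(s)+(g_X-g_Y)\Bigl(2\psi(s)+\frac1s\Bigr)-c'\Bigr|
\le\frac{Cg|s|^2}{R^2}
\end{equation}
for $\re s\ge2$, $|s|\le R/8$.

The two unknowns $g_X-g_Y$ and $c'$ are found on the positive ray, where
Lemma~\ref{lem_ray} applies. Comparing \eqref{eq_rep} at $s=2$ and $s=R/8$ gives
$$
|g_X-g_Y|\bigl(2\psi(R/8)-2\psi(2)-\tfrac12\bigr)\le Cg .
$$
Since $\psi(s)\to\infty$ as $s\to+\infty$, we have $g_X=g_Y$ for $R\ge R_0(g)$. Then
\eqref{eq_rep} at $s=R^{2/3}$ gives $|c'|\le CgR^{-2/3}$, and \eqref{eq_ratio}
follows. \qed

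\medskip
The points $2+iy$ with $|y|\le R/10$ lie in the region \eqref{eq_ratio}. Hence for
$R\ge R_0$
\begin{equation}\label{eq_inner}
\int_{|y|\le R/10}\frac{|P_X(2+iy)-P_Y(2+iy)|^2}{4+y^2}\,dy
\le Cg^2\bigl(R^{-4/3}+R^{-1}\bigr).
\end{equation}

\bigskip

{\bf 6. Estimate of the lengths.}

\begin{theorem}\label{th_stab}
Let $X$ and $Y$ have genus at most $g$ and satisfy \eqref{eq_same}. If $R\ge R_0(g)$,
then $g_X=g_Y$ and
\begin{equation}\label{eq_F}
\int_0^\infty|F_X(t)-F_Y(t)|^2e^{-4t}dt\le\frac{Cg^2}R .
\end{equation}
For every $L\ge1$ there is $R_1(g,L)$ such that for $R\ge R_1$
$$
|\ell_j(X)-\ell_j(Y)|\le C_{g,L}R^{-\alpha_j},\qquad\alpha_j=4^{-j},
$$
whenever $\min(\ell_j(X),\ell_j(Y))\le L$. No constant depends on the injectivity
radii.
\end{theorem}

{\bf Proof.} The genera are equal by Lemma~\ref{lem_ratio}. Substituting
\eqref{eq_outer} and \eqref{eq_inner} in \eqref{eq_integral} gives \eqref{eq_F}. By
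the Cauchy--Schwarz inequality, the number $\eta$ in Lemma~\ref{lem_match} is at most
$C_{g,L}R^{-1/2}$, and that lemma gives the last assertion. \qed

\begin{cor}\label{cor_number}
Let $g_X,g_Y\le g$ and $\inj X\ge\varepsilon$, where $\varepsilon\le\frac12$.
Condition \eqref{eq_same} holds if
$$
\lambda_j(X)=\lambda_j(Y)\qquad\text{for all }
j\le CgR\Bigl(R+\log\frac1\varepsilon\Bigr).
$$
\end{cor}

{\bf Proof.} We have $B_X\le Cg\log(1/\varepsilon)$. By \eqref{eq_weyl}, the range of
indices includes $j=N_X(R)$, which is the first index with
$\lambda_j(X)>\frac14+R^2$. \qed

\bigskip

{\bf 7. Surfaces with many common eigenvalues.}

We now show that the factor $\log(1/\varepsilon)$ in Corollary~\ref{cor_number} cannot
be avoided and that the conjecture fails. The plan is as follows. We build a surface
with an involution $\tau$ that rotates certain short geodesics through half of their
length. The even functions give many eigenvalues below $2/5$, by \eqref{eq_lower},
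and the odd functions give none. A half twist along one of these geodesics does not
change the even part of the spectrum, but it changes the lengths.

\begin{theorem}\label{th_counter}
Let $0<\varepsilon\le1/24$ and
$\mu(\varepsilon)=\frac15\log(1/\varepsilon)-3$.

{\rm (a)} For every $g\ge2$ there are surfaces $X$ and $Y$ of genus $g$, with
injectivity radii at least $\varepsilon$, that are not isospectral but have the same
eigenvalues in $[0,2/5]$, counted with multiplicities. There are at least
$(g-1)\mu(\varepsilon)$ such eigenvalues. Consequently
$$
m(g,\varepsilon)\ge(g-1)\mu(\varepsilon),
$$
and the Buser--Courtois conjecture is false in every genus.

{\rm (b)} There are surfaces of genus $3$ and of genus $2$, with injectivity radii at
least $\varepsilon$, that have the same eigenvalues in $[0,2/5]$, and there are at
least $2\mu(\varepsilon)$ such eigenvalues.
\end{theorem}

The proof takes several lemmas. Fix $0<a\le1/6$. Let $\mathcal H$ be the right-angled
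hexagon whose sides have lengths $a,b,a,b,a,b$ in this order. We call the sides of
length $a$ the \emph{bases} and those of length $b$ the \emph{seams}. The hexagon has
the symmetry group of an equilateral triangle. Its axes of symmetry cut it into six
trirectangles with acute angle $\pi/3$ at the centre. Let $h$ be the distance from the
centre to a base. The formulas for a trirectangle \cite[Theorem 2.3.1]{Buser} give
\begin{equation}\label{eq_hex}
\sinh\frac a2\sinh\frac b2=\frac12,\qquad\cosh h=\frac2{\sqrt3}\cosh\frac b2 .
\end{equation}
In particular $\sinh\frac b2>5$, so that $b/2<h<b$. Also
\begin{equation}\label{eq_ah}
a^2\cosh^2h=\frac43\Bigl(a^2+\frac{a^2}{4\sinh^2(a/2)}\Bigr)\le\frac43(1+a^2).
\end{equation}
Let $d_i$, $i=1,2,3$, be the distance to the line containing the $i$-th base.

\begin{lemma}\label{lem_hex}
The set $Q_i=\mathcal H\cap\{d_i<h\}$ is the full Fermi rectangle of height $h$ over
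the $i$-th base. Almost every point of $\mathcal H$ lies in one or two of the sets
$Q_i$. For $i\ne k$ we have $d_i+d_k\ge b$ on $\mathcal H$, with equality only on the
seam joining these two bases.
\end{lemma}

{\bf Proof.} The hexagon lies between the two perpendiculars to the $i$-th base at its
ends, which contain the adjacent seams. The other two bases are at distance $b>h$ from
the line of this base. The opposite seam is at distance greater than $h$, because the
common perpendicular passes through the centre. This proves the first assertion.

The functions $d_i$ are convex. At the vertices of a trirectangle adjacent to the
$i$-th base, $d_i$ takes the values $0,0,b/2,h$. So the closures of the $Q_i$ cover
$\mathcal H$. The set $Q_1\cap Q_2\cap Q_3$ is convex and invariant under the rotation
of order three. If it were not empty it would contain the centre, where $d_i=h$.

The last assertion holds because the seam is the unique common perpendicular of the
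two lines. \qed

\medskip
Let $\omega=e^{i\pi/3}$ and $\Lambda=\mathbb Z+\omega\mathbb Z$, and triangulate the
plane by equilateral triangles with vertices in $\Lambda$. Let $\Lambda'$ be either
$\mathbb Z+2\omega\mathbb Z$ or $2\Lambda$. In the torus $\mathbb C/\Lambda'$ replace
each triangle by a copy of $\mathcal H$, edges corresponding to seams and corners to
bases, and glue the copies along the seams. The result is a hyperbolic torus with two
or four geodesic boundary circles, one for each vertex. We call it a \emph{block} and
denote it by $T_2$ or $T_4$.

Each boundary circle consists of six bases and has length $\ell=6a\le1$. We
parametrize it by $t\in\mathbb R/6\mathbb Z$, proportionally to arc length, so that
$t=j$ is the end of the seam that leaves the vertex in the direction $\omega^j$. Since
$2\Lambda\subset\Lambda'$, the map $z\mapsto-z$ fixes every vertex. It induces an
isometric involution $\tau$ of the block, which acts on each boundary circle by
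$t\mapsto t+3$.

\begin{lemma}\label{lem_odd}
If $u\in H^1$ on a block and $u\circ\tau=-u$, then
$$
\int|\nabla u|^2\ge\frac{\pi^2}{24(1+a^2)}\int|u|^2,
\qquad\text{and}\qquad\frac{\pi^2}{24(1+a^2)}>\frac25 .
$$
\end{lemma}

{\bf Proof.} By Lemma~\ref{lem_hex}, the six rectangles $Q_i$ over a boundary circle
fit together into an isometrically immersed annulus $0\le x<h$ with metric
$dx^2+\ell^2\cosh^2x\,d\theta^2$. The involution acts on it by
$\theta\mapsto\theta+\frac12$. So the pull-back of $u$ has zero mean on almost every
circle $x=\mathrm{const}$. These circles have length at most $6a\cosh h$, and
Wirtinger's inequality gives
$$
\int|\nabla u|^2\ge\Bigl(\frac{\pi}{3a\cosh h}\Bigr)^2\int|u|^2
$$
on the annulus. Now sum over the boundary circles. Almost every point of the block is
covered at least once and at most twice, so we lose at most a factor $2$. Together
with \eqref{eq_ah} this gives the first inequality. For $a\le1/6$ the constant is at
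least $3\pi^2/74>2/5$. \qed

\medskip
We glue boundary circles by maps $t\mapsto c-t$. These give orientable surfaces and
commute with $\tau$, so $\tau$ extends to an isometry of the glued surface.

\begin{lemma}\label{lem_glued}
Let a surface $S$ be glued in this way from blocks along $q$ circles. Then every
eigenfunction of $S$ with eigenvalue in $[0,2/5]$ is $\tau$-invariant. There are at
least
$$
q\Bigl(\frac6{25}\log\frac1{6a}-\frac32\Bigr)
$$
such eigenvalues, and $\inj S\ge a/2$.
\end{lemma}

{\bf Proof.} The odd part of an eigenfunction with eigenvalue at most $2/5$ vanishes,
by Lemma~\ref{lem_odd} summed over the blocks.

Next apply \eqref{eq_lower} with $r^2=3/20$, for which $2r/\pi>6/25$ and
$1/(2\pi r)<1/2$. The $q$ gluing circles are short geodesics with
$w_\gamma\ge\log(1/(6a))$. The other short geodesics, if any, may be left out of
\eqref{eq_lower}, since its proof treats each collar separately. This gives the count.

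A closed geodesic that crosses a gluing circle crosses its collar, and so is longer
than $1$. A closed geodesic in the interior of a block passes through some hexagon
from one seam to another, and so has length at least $a$. The gluing circles have
length $6a$. Hence $\inj S\ge a/2$. \qed

\medskip
Let $\partial_0$ and $\partial_1$ be the boundary circles of $T_2$ that correspond to
the vertices $0$ and $\omega$. The edges in the directions $\pm1$ are loops. So
exactly four seams join $\partial_0$ to $\partial_1$. They run from $t=j$ on
$\partial_0$ to $t=j+3$ on $\partial_1$, where $j\in\{1,2,4,5\}$. We call them the
\emph{connecting seams}.

Take $g-1$ copies of $T_2$, indexed cyclically, and glue $\partial_1$ of each copy to
$\partial_0$ of the next. Let $X$ be the surface obtained by using $t\mapsto5-t$ in
all the gluings. Let $Y$ be the surface obtained by using $t\mapsto2-t$ in one gluing
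and $t\mapsto5-t$ in the others. Both have Euler characteristic $-2(g-1)$, and hence
genus $g$.

\begin{lemma}\label{lem_noniso}
The surfaces $X$ and $Y$ are not isospectral.
\end{lemma}

{\bf Proof.} A closed curve on $X$ or $Y$ has a winding number around the cycle of
blocks. Write $F_X=F_X^{\rm even}+F_X^{\rm odd}$ according to the parity of the
winding numbers of the closed geodesics, iterates included, and similarly for $Y$.

Let $\widetilde X$ and $\widetilde Y$ be the double covers defined by this parity.
They are cycles of $2(g-1)$ blocks. A primitive even geodesic has two primitive lifts
of the same length. A primitive odd geodesic has one lift, of twice the length.
Therefore
$$
F_{\widetilde X}=2F_X^{\rm even},\qquad F_{\widetilde Y}=2F_Y^{\rm even}.
$$
In $\widetilde Y$ two of the gluings are $t\mapsto2-t$. Apply $\tau$ to the $g-1$
blocks lying between them on one side. This turns both into $t\mapsto5-t$ and leaves
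the other gluings unchanged. So $\widetilde X$ and $\widetilde Y$ are isometric, and
$F_X^{\rm even}=F_Y^{\rm even}$. If $X$ and $Y$ were isospectral, Huber's theorem
would give $F_X=F_Y$, and hence
\begin{equation}\label{eq_odd}
F_X^{\rm odd}=F_Y^{\rm odd}.
\end{equation}

We claim that an arc in $T_2$ from $\partial_0$ to $\partial_1$ has length at least
$b$, with equality only for the connecting seams. Indeed, the midpoint of an arc of
length at most $b$ is within distance $b/2<h$ of both circles. The shortest paths from
it to the two circles are perpendiculars, so by Lemma~\ref{lem_hex} they lie in the
hexagons containing the midpoint. The last assertion of that lemma shows that both
paths have length $b/2$ and together form a connecting seam. The arc is then this
seam.

A closed geodesic with odd winding number crosses every block from one boundary circle
to the other. Its length is therefore at least $(g-1)b$. Equality holds only if it
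consists of $g-1$ connecting seams, one in each block.

Follow the connecting seam that starts at $t=j$. Under the gluing $t\mapsto5-t$ it
continues in the next block from $t=2-j$. Under the gluing $t\mapsto2-t$ it continues
from $t=-1-j$. For $j=2$ or $5$ the new value is $0$ or $3$ in both cases, and no
connecting seam starts there. For $j=1$ or $4$ the first gluing preserves $j$, while
the second interchanges $1$ and $4$.

Thus on $X$ the seams with $j=1$ form a closed geodesic of length $(g-1)b$ and winding
number one. On $Y$ no chain of connecting seams closes up after one turn. Hence
$$
F_X^{\rm odd}\bigl((g-1)b\bigr)>0=F_Y^{\rm odd}\bigl((g-1)b\bigr),
$$
which contradicts \eqref{eq_odd}. \qed

\medskip

{\bf Proof of Theorem \ref{th_counter}.}
Take $a=4\varepsilon\le1/6$. Since $\frac6{25}\log24+\frac32<3$, we have
$$
\frac6{25}\log\frac1{6a}-\frac32\ge\mu(\varepsilon).
$$

(a) Let $X$ and $Y$ be the surfaces just constructed. A function in $H^1(X)$ or
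$H^1(Y)$ is a collection of $H^1$ functions on the blocks with matching boundary
values. For $\tau$-invariant functions the boundary values have period $3$ in $t$, so
the matching conditions for $t\mapsto5-t$ and for $t\mapsto2-t$ are the same. The
spaces of invariant $H^1$ functions on $X$ and $Y$ therefore coincide, together with
the forms $\int|u|^2$ and $\int|\nabla u|^2$. So the two Laplacians have the same
spectrum on invariant functions.

By Lemma~\ref{lem_glued} with $q=g-1$, this common spectrum includes all the
eigenvalues of both surfaces in $[0,2/5]$. There are at least $(g-1)\mu(\varepsilon)$
of them, and both injectivity radii are at least $2\varepsilon$. By
Lemma~\ref{lem_noniso} the surfaces are not isospectral.

(b) Glue the four boundary circles of $T_4$ in pairs by $t\mapsto-t$. This gives a
surface $S$ of genus $3$. The only fixed points of $z\mapsto-z$ on
$\mathbb C/2\Lambda$ are the four vertices, so $\tau$ acts freely on $S$. The quotient
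$S/\tau$ is a surface of genus $2$, and
$\inj(S/\tau)\ge\frac12\inj S\ge\varepsilon$. Its spectrum is the spectrum of $S$ on
invariant functions. It remains to apply Lemma~\ref{lem_glued} with $q=2$. \qed

\begin{cor}\label{cor_genus}
Let $g\ge3$. Let $m_*(g,\varepsilon)$ be the least $m$ such that any two surfaces of
genus at most $g$, with injectivity radii at least $\varepsilon$ and with the same
eigenvalues $\lambda_0,\dots,\lambda_m$, have the same genus. Then for
$\varepsilon\le1/24$
$$
\frac25\log\frac1\varepsilon-6\le m_*(g,\varepsilon)\le C_g\log\frac1\varepsilon .
$$
\end{cor}

{\bf Proof.} The lower bound is Theorem~\ref{th_counter}(b). The upper bound follows
from Theorem~\ref{th_stab} and Corollary~\ref{cor_number} with $R=R_0(g)$. \qed

\medskip
We do not prove an upper bound for $m(g,\varepsilon)$ itself, since
Theorem~\ref{th_stab} recovers the lengths only approximately. It remains open whether
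the eigenvalues below some level depending only on $g$ determine the whole spectrum.
If they do, then $m(g,\varepsilon)$ also has exact order $\log(1/\varepsilon)$.

\end{document}
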